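\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{corA}[theoA]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ch}{\mathsf{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\hocolim}{hocolim}

\title{\bf Banach--Mazur compacta and the conjugacy of maximal tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

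\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{\emph{Mathematics Subject Classification:} 57N20, 57S10, 54B20, 46B20, 55P91.

\emph{Key words and phrases:} Banach--Mazur compactum, Hilbert cube, hyperspace, orbit space, Webb's conjecture, maximal torus.}}

\begin{abstract}
A question of Pe{\l}czy\'nski asks whether the Banach--Mazur compactum of $n$-dimensional real normed spaces is homeomorphic to the Hilbert cube. Ageev and Bogatyi showed in 1998 that the answer is negative for $n=2$. We prove that it is positive for every $n\geq 3$, and also for complex and quaternionic spaces of any dimension $n\geq 2$. The problem is treated as an analogue of Webb's conjecture, in which the contractibility of an orbit space is derived from the conjugacy of maximal tori. The same method shows that, for any action of a compact group on a non-degenerate Peano continuum, the orbit space of the hyperspace is a Hilbert cube unless the action is a transitive action on a finite-dimensional torus. Discrete Morse theory on the poset of subtori shows that all of these actions are true exceptions. In particular, we answer a question of West for every compact connected Lie group.
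\end{abstract}

\section{Introduction}

Let $\K$ be one of $\R$, $\mathbb{C}$ and $\mathbb{H}$. The Banach--Mazur compactum $\BM_\K(n)$ is the set of isometry classes of $n$-dimensional normed spaces over $\K$, with the distance $\log\inf\|a\|\|a^{-1}\|$, where $a$ runs over the linear isomorphisms between two given spaces. Pe{\l}czy\'nski asked whether $\BM_\R(n)$ is an absolute retract, and whether it is homeomorphic to the Hilbert cube $Q=[0,1]^{\mathbb{N}}$ (see \cite[Problem 899]{Wes90}). The first question was answered positively by Ageev, Bogatyi and Fabel \cite{ABF98} and by Antonyan \cite{Ant00}. The second has a negative answer for $n=2$ by \cite{AB98} and \cite{Ant00}. For general $n$, the complement of the Euclidean point is known to be a $Q$-manifold \cite{Ant03,ABR04}, but as far as we know the second question has not been decided for any $n\geq 3$. Our first result says that the real plane is the only exception.

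\begin{theoA}
\label{thm:BM}
The compactum $\BM_\R(n)$ is homeomorphic to the Hilbert cube for every $n\geq 3$. The same holds for $\BM_{\mathbb{C}}(n)$ and $\BM_{\mathbb{H}}(n)$ for every $n\geq 2$.
\end{theoA}

The space of affine equivalence classes of all convex bodies in $\R^n$ is homeomorphic to $\BM_\R(n)$ by \cite{AJ13}, so it too is a Hilbert cube when $n\geq 3$.

There is a parallel problem for hyperspaces. By a Peano continuum we mean a compact, connected and locally connected metric space $M$ with more than one point. The space $2^M$ of its non-empty closed subsets is a Hilbert cube by the theorem of Curtis and Schori \cite{CS78}. West asked whether, for a compact connected Lie group $G$ acting on itself by translations, the orbit space $2^G/G$ is an absolute retract, and whether it is a Hilbert cube \cite[Problem 1022]{Wes90}. For the circle group it is not a Hilbert cube, by a theorem of Toru\'nczyk and West \cite{TW80}. Antonyan \cite{Ant03} proved that $2^M/G$ is an absolute retract for every action of a compact Lie group, and a Hilbert cube when $G$ is finite. We are able to treat all actions of all compact groups.

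\begin{theoA}
\label{thm:Hyper}
Let a compact group $G$ act on a Peano continuum $M$. If the action is not transitive, or if $M$ is not homeomorphic to a finite-dimensional torus, then $2^M/G$ is homeomorphic to the Hilbert cube.
\end{theoA}

\begin{corA}
\label{cor:West}
If $G$ is a non-abelian compact connected Lie group, then $2^G/G$ is homeomorphic to the Hilbert cube.
\end{corA}

Our approach has a parallel in finite group theory. Webb conjectured \cite{Web87}, and Symonds proved \cite{Sym98}, that the complex of non-trivial $p$-subgroups of a finite group of order divisible by $p$ has a contractible orbit space. Bux \cite{Bux99} derived this from Sylow's theorem by means of Bestvina--Brady Morse theory \cite{BB97}. For finite reductive groups, Rossi \cite{Ros24} removed the prime from the picture. He works with centralisers of tori in place of $p$-subgroups, and shows that the contractibility of the resulting orbit spaces amounts to a conjugacy theorem for the extremal objects.

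We study a similar contractibility question for compact groups. Theorem \ref{thm:BM} and the transitive case of Theorem \ref{thm:Hyper} reduce to the contractibility of an orbit space $Y/G$, where $Y$ consists of non-Euclidean norms or of proper closed subsets. We make no attempt to describe the stabilisers occurring in $Y$, and look only at the tori that they contain. If the maximal tori of $G$ are among these, then their conjugacy forces $Y/G$ to be contractible. The criterion of Bux used in \cite{Ros24} concerns discrete groups, and in this direction we use Oliver's transfer \cite{Oli82}. In the opposite direction we do use Morse theory. For a torus acting on itself, the extremal objects are the subtori of codimension one. Once the rank is at least two they are not conjugate, and their descending links produce homology. This gives the converse of Theorem \ref{thm:Hyper}.

\begin{theoA}
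\label{thm:Converse}
Let a compact group $G$ act transitively on a space $M$ homeomorphic to the torus $\T^r$, with $1\leq r<\infty$. Then the reduced rational homology of $(2^M\setminus\{M\})/G$ is non-zero and concentrated in the degrees $r+1,r+3,r+5,\dots$, and $2^M/G$ is not a Hilbert cube. For $G=\T^r$ all of these degrees occur, and the spaces $2^{\T^r}/\T^r$ are pairwise non-homeomorphic.
\end{theoA}

Section \ref{sec:Spaces} describes the two families of $G$-spaces and the properties that they share. In Section \ref{sec:Tori} we introduce a condition, called (T-fix), and prove that it implies the contractibility of the orbit space. The Morse theoretic computation occupies Section \ref{sec:Morse}, and the results stated above are deduced in Section \ref{sec:Proofs}.

\section{Equivariant retracts defined by norms and closed subsets}
\label{sec:Spaces}

Throughout, $G$ is a compact metrisable group, $G^\circ$ is its identity component, and subgroups of compact groups are closed. Maps and actions are continuous, and metrics on $G$-spaces are invariant unless we say otherwise. We write AR and ANR for absolute retract and absolute neighbourhood retract.

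A metrisable $G$-space $X$ is a \emph{$G$-AR} if every $G$-map to $X$ from a closed invariant subspace of a metrisable $G$-space has an equivariant extension. This property passes to equivariant retracts. It holds for a compact convex invariant subset of a Banach space with a linear action, as one sees by averaging an extension given by Dugundji's theorem. We need the following result from \cite{Ant90}.

\begin{theo}[Antonyan]
\label{thm:Antonyan}
If $X$ is a $G$-AR, then $X/G$ is an AR.
\end{theo}

\begin{defin}
Let $X$ be a compact $G$-AR.
\begin{enumerate}
\item A fixed point $x_0$ is an \emph{apex} of $X$ if there is a $G$-homotopy $h_t:X\to X$ with $h_0=\mathrm{id}$, $h_1(X)=\{x_0\}$ and $h_t^{-1}(x_0)=\{x_0\}$ for all $t<1$.
\item An invariant open subset $Y\subseteq X$ is \emph{flexible} if, for every compact invariant $C\subseteq Y$ and every $\eps>0$, there are $G$-maps $f_1,f_2:C\to X$ that are $\eps$-close to the inclusion and have disjoint images.
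\end{enumerate}
\end{defin}

A smooth manifold with a smooth action of a compact Lie group is an equivariant CW-complex \cite{Ill83}. The following standard approximation will therefore allow us to argue cell by cell.

\begin{lem}
\label{lem:Domination}
Let $Y$ be an invariant open subset of a compact $G$-AR $X$, let $C\subseteq Y$ be compact and invariant, and let $\eps>0$. Then there are an invariant open subset $K$ of a finite-dimensional representation of $G$ and $G$-maps $\alpha:C\to K$ and $\beta:K\to Y$ such that $\beta\alpha$ is $\eps$-close to the inclusion and $G$-homotopic to it in $Y$.
\end{lem}

\begin{proof}
Embed $X$ equivariantly in the Banach space $E$ of continuous functions on $X$ by $x\mapsto d(x,\cdot)$, and let $\rho:E\to X$ be a $G$-retraction. Choose $\delta>0$ so that, for each $c\in C$, the $\delta$-ball around $c$ is sent by $\rho$ into $Y$ and within $\eps$ of $c$. By the Peter--Weyl theorem, the union of the finite-dimensional invariant subspaces is dense in $E$. Using a partition of unity, we find such a subspace $F$ and a map $a:C\to F$ with $\|a(c)-c\|<\delta$ for all $c$. The $G$-map $\alpha(c)=\int_G g^{-1}a(gc)\,dg$ satisfies the same inequality. Take $K=F\cap\rho^{-1}(Y)$ and $\beta=\rho|_K$. The homotopy is $\rho((1-t)c+t\alpha(c))$.
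\end{proof}

We now recall the model of the Banach--Mazur compactum by norms in a distinguished position (compare \cite{ABF98,Ant00}). Let $n\geq 2$, let $e$ be the Euclidean norm on $\K^n$, with unit ball $B$ and unit sphere $\Sigma$, and put $\nu=\dim_\R\K^n$. The group $G$ of $\K$-linear isometries of $e$ is $\mathrm{O}(n)$, $\mathrm{U}(n)$ or $\mathrm{Sp}(n)$. It acts on the set $\mathcal{N}$ of $\K$-norms on $\K^n$, which we regard as a subset of the Banach space of continuous functions on $\Sigma$.

By John's theorem \cite{Joh48}, the unit ball of $p\in\mathcal{N}$ contains a unique ellipsoid $E_p$ of maximal volume and is contained in $\sqrt{\nu}E_p$. Uniqueness implies that $E_p$ depends continuously on $p$ and is invariant under scalars of modulus one. Hence the positive definite operator $a_p$ with $a_pB=E_p$ is $\K$-linear. Set
\[J=\{p\in\mathcal{N}\mid E_p=B\},\qquad J^\star=J\setminus\{e\}.\]
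Then $\rho(p)=p\circ a_p$ defines a $G$-retraction $\rho:\mathcal{N}\to J$. For $\K=\R$, the next lemma is essentially contained in \cite{Ant00,Ant03}. We give a proof that is valid for all three choices of scalars.

\begin{lem}
\label{lem:Norms}
With this notation, the following hold.
\begin{enumerate}
\item $J$ is a compact $G$-AR with apex $e$, and $J/G$ is homeomorphic to $\BM_\K(n)$.
\item $J^\star$ is flexible.
\item If $H\leq G$ permutes the summands of an orthogonal decomposition $\K^n=V_1\oplus\dots\oplus V_m$ into $m\geq 2$ non-zero $\K$-subspaces, then $(J^\star)^H$ is contractible.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\mathcal{D}=\{p\in\mathcal{N}\mid \nu^{-1/2}e\leq p\leq e\}$ is convex, and it is compact by the Arzel\`a--Ascoli theorem. It retracts equivariantly onto $J$, so $J$ is a compact $G$-AR. A linear isometry between two members of $J$ preserves $B$ and thus lies in $G$. Therefore $J/G\to\BM_\K(n)$ is a continuous bijection, and hence a homeomorphism. Comparing unit balls, we see that
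\begin{equation}
\label{eq:Between}
p\in J,\quad p'\in\mathcal{N},\quad p\leq p'\leq e\quad\Longrightarrow\quad p'\in J.
\end{equation}
The homotopy $h_t(p)=(1-t)p+te$ now shows that $e$ is an apex. This proves (i).

For (ii), let $\kappa_j$ be the multiple of $g\mapsto(\nu+\mathrm{tr}_\R(g))^j$ with integral $1$ over $G$. These are non-negative class functions whose mass concentrates at the identity as $j\to\infty$. For $p\in J$ put
\[p_j(v)=\int_G\kappa_j(g)\,p(g^{-1}v)\,dg.\]
The maps $p\mapsto p_j$ are $G$-maps $J\to\mathcal{D}$ that converge uniformly to the inclusion. For fixed $v$, the value $p_j(hv)=\int_G\kappa_j(hg)p(g^{-1}v)\,dg$ is a polynomial in the real matrix entries of $h\in G$. Since $G$ is transitive on $\Sigma$, it follows that $p_j$ is real analytic away from the origin. So, for large $j$, the $G$-map $f_1(p)=\rho(p_j)$ is $\eps$-close to the identity, and its values are analytic away from the origin.

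We may assume that $\eps<1$. On $\Sigma$, a norm $p\in J^\star$ has maximum $1$ and minimum $\mu(p)<1$. Define
\[f_2(p)=\max\big\{p,\ (\mu(p)+\eps(1-\mu(p)))\,e\big\}.\]
By \eqref{eq:Between} this is a $G$-map $J^\star\to J$, and it is $\eps$-close to the inclusion. The function $f_2(p)$ is constant on a non-empty open subset of the connected manifold $\Sigma$, but not on all of $\Sigma$. Thus it is not analytic, and $f_1$ and $f_2$ have disjoint images.

We turn to (iii). As $J^H$ is a retract of the convex set $\mathcal{D}^H$, its open subset $(J^\star)^H$ is an ANR, and it suffices to prove weak contractibility. Squaring identifies $\mathcal{N}^H$ with a convex set $\mathcal{C}$ of functions on $\Sigma$. Let $\mathcal{Q}$ be the finite-dimensional space of real quadratic forms. We have $\rho(p)=e$ exactly when $p^2\in\mathcal{Q}$, so $(J^\star)^H$ is a retract of $\mathcal{C}\setminus\mathcal{Q}$.

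The norm $p(v_1+\dots+v_m)=\max_i e(v_i)$ is $H$-invariant and maps $\Sigma$ onto $[m^{-1/2},1]$. The functions $\max\{p,c\}^2$ with $m^{-1/2}<c<1$ belong to $\mathcal{C}$. They are linearly independent, because $t\mapsto\max\{t,c\}^2$ fails to be differentiable exactly at $c$. So $\mathcal{C}$ spans an infinite-dimensional space, and in particular $\mathcal{C}\setminus\mathcal{Q}$ is non-empty. A map from a sphere to $\mathcal{C}\setminus\mathcal{Q}$ stays at a positive distance from $\mathcal{Q}$. By a partition of unity, it is homotopic in $\mathcal{C}\setminus\mathcal{Q}$ to a map with values in a finite-dimensional subspace $F\supseteq\mathcal{Q}$. The straight-line homotopy to a point of $\mathcal{C}\setminus F$ then contracts it without meeting $\mathcal{Q}$.
\end{proof}

Next, let $G$ be any compact metrisable group acting on a Peano continuum $M$. We use three classical facts about Peano continua. First, $2^M$ is an AR \cite{Woj39}. Secondly, there is a homotopy $k_t:2^M\to 2^M$ such that $k_0=\mathrm{id}$ and $k_t(A)$ is finite for all $A$ and all $t>0$ (see \cite{Cur86} or \cite[Theorem 5.1]{KSY05}). Thirdly, $M$ admits a geodesic metric \cite{Bin49}, which need not be invariant. The closed $s$-neighbourhood $b_s(A)$ of $A$ in this metric depends continuously on the pair $(s,A)$.

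In the following proof, the comparison of thin and thick sets is taken from Toru\'nczyk's proof of the Curtis--Schori theorem \cite{Tor80}, and averaging by unions is taken from \cite{Ant03}.

\begin{lem}
\label{lem:Hyperspace}
Put $X=2^M$ and $X^\star=X\setminus\{M\}$. Then $X$ is a compact $G$-AR and the following hold.
\begin{enumerate}
\item If $H\leq G$ is not transitive on $M$, then $(X^\star)^H$ is contractible.
\item If $G$ is not transitive, then $X$ is flexible.
\item If $G$ is transitive, then $X^\star$ is flexible and $M$ is an apex of $X$.
\end{enumerate}
\end{lem}

\begin{proof}
For any map $f$ from a metrisable $G$-space to $X$, the formula $f^G(z)=\bigcup_{g\in G}g^{-1}f(gz)$ defines a $G$-map. It agrees with $f$ on any invariant subspace on which $f$ is equivariant. Since $X$ is an AR, it is therefore a $G$-AR.

Suppose that $H$ is not transitive. Then $M/H$ is a Peano continuum and $X^H\cong 2^{M/H}$. An $H$-orbit with an interior point would be open and closed in $M$, so all $H$-orbits are nowhere dense. Write $D\subseteq X^\star$ for the invariant set of nowhere dense members of $X$. The second fact above, applied to $M/H$, gives a homotopy $k^H_t:X^H\to X^H$ that starts at the identity and takes values in $D$ for $t>0$. Hence $k_1^H$ is a homotopy inverse of the inclusion of $(X^\star)^H$ in the contractible space $X^H$, which proves (i).

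Let $Y=X$ in case (ii) and $Y=X^\star$ in case (iii). In both cases, no transitive subgroup fixes a point of $Y$. Given $C$ and $\eps$, take $\alpha:C\to K$ and $\beta:K\to Y$ from Lemma \ref{lem:Domination}, applied with $\eps/2$. We construct, by induction on the skeleta of $K$, a $G$-homotopy $\beta_t:K\to X$ with $\beta_0=\beta$ and $\beta_t(K)\subseteq D$ for $t>0$. Consider a cell $G/H\times\Delta$. The subgroup $H$ fixes a point of $Y$, so it is not transitive. We are given a map to $X^H$ on the subspace $R=(\Delta\times\{0\})\cup(\partial\Delta\times[0,1])$. Extend it to a map $\gamma:\Delta\times[0,1]\to X^H$, and choose $\lambda:\Delta\times[0,1]\to[0,1]$ with zero set $R$. Then $z\mapsto k^H_{\lambda(z)}(\gamma(z))$ extends the homotopy over the cell. For small $t>0$, the $G$-map $f_1=\beta_t\alpha$ is $\eps$-close to the inclusion of $C$ and takes values in $D$.

For small $s>0$ the map $b_s$ is $\eps$-close to the identity. Since the metric on $X$ is the Hausdorff metric of an invariant metric on $M$, the same is true of $f_2=b_s^G$. All values of $f_2$ have non-empty interior, so $Y$ is flexible.

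Finally, suppose that $G$ is transitive, and let $u(A)=\int_M d(x,A)\,dx$, where $dx$ is the invariant probability measure. This measure has full support. So $u$ is a continuous invariant function on $X$ that vanishes only at $M$ and decreases strictly under proper inclusions. The sets $b_s^G(A)$ increase continuously from $A$ to $M$ as $s$ runs over a compact interval. Hence, for $t\in[0,1]$, exactly one of these sets, say $h_t(A)$, satisfies $u(h_t(A))=(1-t)u(A)$. The function $(t,A)\mapsto h_t(A)$ is equivariant and has a closed graph, so it is continuous. It exhibits $M$ as an apex.
\end{proof}

\section{Conjugacy of maximal tori and contractibility of orbit spaces}
\label{sec:Tori}

A \emph{pro-torus} is a compact connected abelian group. In a compact connected group, the maximal pro-tori are conjugate and self-centralising, and they are sent to maximal pro-tori by surjective homomorphisms \cite[Chapter 9]{HM06}. In a Lie group they are just the maximal tori, and this case suffices for Theorem \ref{thm:BM} and Corollary \ref{cor:West}.

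\begin{defin}[T-fix]
A $G$-space $Y$ satisfies (T-fix) if, for every surjective homomorphism $q:G\to\overline{G}$ onto a Lie group, there is a subgroup $L\leq G$ such that $q(L)$ is the normaliser of a maximal torus of $\overline{G}$ and $Y^H$ is contractible for all $H\leq L$.
\end{defin}

We record two situations in which this condition holds.

\begin{lem}
\label{lem:Tfix}
Let $T$ be a maximal pro-torus of $G$ and let $N$ be its normaliser in $G$.
\begin{enumerate}
\item If $Y^H$ is contractible for all $H\leq N$, then $Y$ satisfies {\rm(T-fix)}.
\item Suppose that $G$ acts faithfully and transitively on a Peano continuum $M$ that is not homeomorphic to a finite-dimensional torus. Then $2^M\setminus\{M\}$ satisfies {\rm(T-fix)}.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q:G\to\overline{G}$ be a Lie quotient, so that $\overline{T}=q(T)$ is a maximal torus. If $q(g)$ normalises $\overline{T}$, then $T$ and $gTg^{-1}$ are maximal pro-tori of $q^{-1}(\overline{T})^\circ$. Thus $hg\in N$ for some $h$ in this group, and $q(g)\in\overline{T}q(N)=q(N)$. So $q(N)$ is the normaliser of $\overline{T}$, and (i) follows with $L=N$.

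For (ii), by Lemma \ref{lem:Hyperspace}(i) it is enough to find a subgroup $L$ that is not transitive and satisfies $q(L)=q(N)$. We may therefore assume that $N$ is transitive. The connected group $N^\circ$ acts trivially on the discrete character group $\widehat{T}$, whence $N^\circ=T$. Now $M/T$ is connected and is a homogeneous space of the profinite group $N/T$, so it is a point. Being abelian and faithful, $T$ then acts simply transitively. Hence $M\cong T$ and $N=TW$, where $W$ is the stabiliser in $N$ of a point $x\in M$. A locally connected pro-torus of finite dimension is a torus \cite[Chapter 8]{HM06}, so the torsion-free group $\widehat{T}$ has infinite rank.

The characters of $\overline{T}$ form a finitely generated $W$-invariant subgroup $\Lambda$ of $\widehat{T}$. The orbits of the compact group $W$ on $\widehat{T}$ are finite, so $\Lambda$ lies in a finitely generated invariant subgroup of larger rank, on which $W$ acts through a finite quotient. Maschke's theorem now provides a non-zero invariant subgroup $\Lambda'\leq\widehat{T}$ with $\Lambda\cap\Lambda'=0$. Its annihilator $S$ is a proper subgroup of $T$ that is normalised by $W$ and satisfies $q(S)=\overline{T}$. For $L=SW$ we obtain $q(L)=q(N)$ and $Lx=Sx\neq M$.
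\end{proof}

The following theorem is due to Oliver \cite{Oli82}. Another construction was given by Lewis, May and McClure \cite{LMM81}.

\begin{theo}[Oliver]
\label{thm:Oliver}
Let $G$ be a compact Lie group, $H$ a subgroup, $K$ a $G$-CW-complex and $\pi:K/H\to K/G$ the projection. For every abelian group $A$ there is a homomorphism $\tau:H^*(K/H;A)\to H^*(K/G;A)$ such that $\tau\circ\pi^*$ is multiplication by the Euler characteristic $\chi(G/H)$.
\end{theo}

We apply it to the normaliser of a maximal torus, as is done in the proof of the Conner conjecture by transfer (see \cite{LMM81}).

\begin{lem}
\label{lem:Onto}
Let $G$ be a compact Lie group, $N$ the normaliser of a maximal torus $T$, and $K$ a smooth $G$-manifold. Then $\pi:K/N\to K/G$ is surjective on integral homology, and every loop in $K/G$ is homotopic to the image of a loop in $K/N$.
\end{lem}

\begin{proof}
By the conjugacy theorem, $G=NG^\circ$ and $G/N$ is the set of maximal tori of $G$. A maximal torus normalised by $T$ is centralised by $T$, and so equals $T$. Hence $\chi(G/N)=\chi((G/N)^T)=1$. By Theorem \ref{thm:Oliver}, the map $\pi^*$ is injective on $H^i(-;\Q/\Z)=\mathrm{Hom}(H_i(-;\Z),\Q/\Z)$, which means that $\pi_*$ is surjective.

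A loop in $K/G$ lifts to a path in $K$ from a point $x$ to a point $gx$ \cite[Theorem II.6.2]{Bre72}. Write $g=wg_0$ with $w\in N$ and $g_0\in G^\circ$. A path from $g_0$ to $1$ allows us to continue the lift to $wx$ inside the orbit $Gx$. The resulting path projects to the required loop in $K/N$.
\end{proof}

We can now prove our analogue of Webb's conjecture.

\begin{prop}
\label{prop:Webb}
Let $Y$ be an invariant open subset of a compact $G$-AR. If $Y$ satisfies {\rm(T-fix)}, then $Y/G$ is contractible.
\end{prop}

\begin{proof}
By Theorem \ref{thm:Antonyan} the space $Y/G$ is open in an AR, so it has the homotopy type of a CW-complex. Taking $H=1$ in (T-fix) shows that it is non-empty and path connected. By the theorems of Hurewicz and Whitehead, it remains to show that every loop and every integral homology class of positive degree is trivial. Each of these is carried by $C/G$ for some compact invariant $C\subseteq Y$. By Lemma \ref{lem:Domination}, it thus comes, up to free homotopy, from $K/G$ under a $G$-map $\beta:K\to Y$. Here $K$ is a manifold on which $G$ acts smoothly through a Lie quotient $\overline{G}$.

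Choose $L$ for this quotient as in (T-fix). Then $K$ is a CW-complex with cells of the form $L/H\times\Delta$. Since $Y^H$ is contractible for every $H\leq L$, induction on the skeleta shows that $\beta$ is $L$-homotopic to a constant map with value in $Y^L$. Consequently the composite
\[K/L\longrightarrow K/G\longrightarrow Y/G\]
is null-homotopic. By Lemma \ref{lem:Onto}, applied to $\overline{G}$, our loop or homology class comes from $K/L$. It is therefore trivial in $Y/G$.
\end{proof}

\section{Morse theory on the poset of subtori}
\label{sec:Morse}

Let $V$ be a rational vector space of dimension $r\geq 1$, and let $\mathcal{S}(V)$ be the poset of its proper subspaces, including $0$. When $V=H_1(T;\Q)$ for a torus $T$, this is the poset of proper subtori of $T$. Write $\Sym^+$ for the part of positive degree of the symmetric algebra. We consider the chain complex $\Ch(V)$ of $\mathcal{S}(V)$ with coefficients in $U\mapsto\Sym^+(V/U)$, so that
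\[\Ch_i(V)=\bigoplus_{U_0<\dots<U_i}\Sym^+(V/U_0).\]
The differential is the alternating sum of the face maps, where the face omitting $U_0$ is induced by $V/U_0\to V/U_1$. It is $\Sym(V)$-linear and preserves the polynomial degree, which we call the \emph{weight}.

We shall twice use the following form of cofinality (see \cite[Section 19.6]{Hir03}). Let $\phi:\mathcal{A}\to\mathcal{B}$ be a map of posets such that $\{a\mid\phi(a)\geq b\}$ has a least element for every $b\in\mathcal{B}$. Then, for any covariant diagram of spaces on $\mathcal{B}$, the map $\phi$ induces a weak equivalence of homotopy colimits. Likewise, it induces an isomorphism on homology with coefficients in any covariant diagram of abelian groups.

The height function in the next proof is the one familiar from Quillen's proof of the Solomon--Tits theorem \cite{Qui73}.

\begin{prop}
\label{prop:Morse}
We have $H_i(\Ch(V))=0$ for $i\neq r-1$, while $H_{r-1}(\Ch(V))$ is non-zero in every weight $k\geq 1$.
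\end{prop}

\begin{proof}
For $r=1$ the complex is $\Sym^+(V)$, placed in degree $0$. Let $r\geq 2$ and fix a line $\ell\leq V$. Give height $1$ to the hyperplanes $P$ with $V=P\oplus\ell$, and height $0$ to all other vertices. No two vertices of height $1$ are comparable, and the descending link of $P$ is $\mathcal{S}(P)$.

Let $\Ch'$ be the subcomplex spanned by the chains of vertices of height $0$. These vertices are the subspaces $U$ with $U+\ell\neq V$. By cofinality, the inclusion of those containing $\ell$ induces a quasi-isomorphism $\Ch(V/\ell)\to\Ch'$. Its left inverse $\pi:\Ch'\to\Ch(V/\ell)$, induced by $U\mapsto U+\ell$, is then a quasi-isomorphism as well.

The quotient $\Ch(V)/\Ch'$ is a direct sum, over the hyperplanes $P$ of height $1$, of the complexes spanned by the chains ending in $P$. The summand for $P$ is the mapping cone of the map from the chain complex of the descending link to $\Sym^+(V/P)\cong\Sym^+(\ell)$. On the descending link the coefficients split as
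\[\Sym^+(V/U)=\Sym^+(\ell)\oplus\big(\Sym^+(P/U)\otimes\Sym(\ell)\big).\]
The first summand is constant and $\mathcal{S}(P)$ has a least element, so its contribution to the cone is acyclic. The second summand maps to zero in $\Sym^+(V/P)$. Therefore
\[H_i(\Ch(V)/\Ch')\cong\bigoplus_P H_{i-1}(\Ch(P))\otimes\Sym(\ell).\]
On $H_{i-1}(\Ch(P))\otimes 1$, the connecting homomorphism followed by $\pi_*$ is, up to sign, the isomorphism induced by $P\cong V/\ell$. The long exact sequence thus breaks up into short exact sequences
\[0\to H_i(\Ch(V))\to\bigoplus_P H_{i-1}(\Ch(P))\otimes\Sym(\ell)\to H_{i-1}(\Ch(V/\ell))\to 0.\]
The vanishing statement follows by induction. So does the non-vanishing, because each summand already maps onto the right-hand term and there is more than one hyperplane $P$.
\end{proof}

\begin{cor}
\label{cor:Invariants}
For every finite subgroup $W\leq\mathrm{GL}(V)$, we have $H_{r-1}(\Ch(V))^W\neq 0$.
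\end{cor}

\begin{proof}
The chains in the top degree $r-1$ all begin with $U_0=0$. Hence $H_{r-1}(\Ch(V))$ is the module of top-dimensional cycles, and it lies in a free $\Sym(V)$-module. Let $z$ be a non-zero cycle. For each $f\in\Sym(V)$, the cycle $\sum_{w\in W}w(fz)=\sum_{w\in W}w(f)w(z)$ is invariant. By Dedekind's lemma, the distinct automorphisms $w$ of $\Sym(V)$ are linearly independent over its field of fractions. If all these cycles vanished, then every coordinate of every $w(z)$ would be zero, which is not the case.
\end{proof}

\section{Proof of Theorems \ref{thm:BM}, \ref{thm:Hyper} and \ref{thm:Converse}}
\label{sec:Proofs}

We pass from homotopy types to homeomorphism types by Toru\'nczyk's theorem \cite{Tor80}. It states that a locally compact separable ANR is a $Q$-manifold if any two maps into it from a finite-dimensional cube can be approximated by maps with disjoint images, and that a compact AR with this property is homeomorphic to $Q$. Together with Theorem \ref{thm:Antonyan}, this shows that $Y/G$ is a $Q$-manifold whenever $Y$ is a flexible subset of a compact $G$-AR $X$, and that $X/G\cong Q$ if $X$ itself is flexible. The next lemma deals with an apex.

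\begin{lem}
\label{lem:Recognition}
Let $X$ be a compact $G$-AR with apex $x_0$, and suppose that $X^\star=X\setminus\{x_0\}$ is flexible. Then $X/G$ is homeomorphic to $Q$ if and only if $X^\star/G$ is contractible.
\end{lem}

\begin{proof}
The complement of any point in $Q$ is contractible, which gives one implication. For the other, write $Z=X/G$ with the quotient metric, and let $z_0$ and $h_t$ be the point and the homotopy induced by the apex. Let $c_t$ be a contraction of $Z\setminus\{z_0\}$, starting at the identity and ending at a point $z_1$. Fix $\eps>0$ and let $O$ be the open $\eps$-ball around $z_0$. Choose $\delta>0$ such that every $h_t$ maps the closed $3\delta$-ball around $z_0$ into $O$, and choose $\theta<1$ with $h_\theta(Z)\subseteq O$. Writing $s=d(z,z_0)/\delta$, set
\[\varphi(z)=\begin{cases}
z & s\geq 3,\\
h_{(3-s)\theta}(z) & 2\leq s\leq 3,\\
h_\theta(c_{2-s}(z)) & 1\leq s\leq 2,\\
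h_\theta(z_1) & s\leq 1.
\end{cases}\]
This map is continuous, avoids $z_0$, and is $2\eps$-close to the identity. Apply flexibility to the preimage of $\varphi(Z)$ in $X^\star$, and compose the two induced maps of orbit spaces with $\varphi$. We obtain two self-maps of $Z$ that are $3\eps$-close to the identity and have disjoint images. Since $Z$ is a compact AR, Toru\'nczyk's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BM}]
Let $G$ be $\mathrm{O}(n)$, $\mathrm{U}(n)$ or $\mathrm{Sp}(n)$, and let $T$ be its standard maximal torus. The normaliser $N$ of $T$ permutes the isotypic components of $\K^n$, viewed as a real representation of $T$. For $\K=\mathbb{C}$ and $\K=\mathbb{H}$ these are the $n$ coordinate lines. For $\K=\R$ they are $\lfloor n/2\rfloor$ planes, together with a line if $n$ is odd. Under our assumptions there are at least two components, and this is the only step that fails for the real plane. By Lemma \ref{lem:Norms}(iii) and Lemma \ref{lem:Tfix}(i), the space $J^\star$ satisfies (T-fix). Hence $J^\star/G$ is contractible by Proposition \ref{prop:Webb}. Parts (i) and (ii) of Lemma \ref{lem:Norms} allow us to apply Lemma \ref{lem:Recognition}, and we conclude that $\BM_\K(n)\cong J/G\cong Q$.
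\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hyper}]
Choose an invariant metric on $M$ and replace $G$ by its image in the isometry group. Then $G$ is metrisable and acts faithfully. If $G$ is not transitive, then $2^M$ is flexible by Lemma \ref{lem:Hyperspace}(ii), and so $2^M/G\cong Q$. If $G$ is transitive, then $(2^M\setminus\{M\})/G$ is contractible by Lemma \ref{lem:Tfix}(ii) and Proposition \ref{prop:Webb}. The result now follows from Lemma \ref{lem:Hyperspace}(iii) and Lemma \ref{lem:Recognition}.
\end{proof}

A non-abelian compact connected Lie group has non-zero third homotopy group, so it is not homeomorphic to a torus. Corollary \ref{cor:West} is therefore a special case of Theorem \ref{thm:Hyper}. It remains to treat the exceptional actions.

\begin{proof}[Proof of Theorem \ref{thm:Converse}]
We may assume that the action is faithful. A compact group acting faithfully and transitively on a manifold is a Lie group \cite[Section 6.3]{MZ55}, and a compact connected Lie group acting faithfully on a closed aspherical manifold is a torus \cite{CR70}. Thus $T=G^\circ$ is a torus of dimension $r$ that acts simply transitively. We have $G=T\rtimes W$, where the point stabiliser $W$ is finite and acts faithfully on $T$, and hence on $V=H_1(T;\Q)$.

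Put $Y=2^M\setminus\{M\}$. As an invariant open subset of a $G$-AR, it has the equivariant homotopy type of a $G$-CW-complex \cite{Mur83}. In particular,
\begin{equation}
\label{eq:Invariants}
H_*(Y/G;\Q)\cong H_*(Y/T;\Q)^W.
\end{equation}
Let $\mathcal{P}$ be the poset of proper subgroups of $T$. By Lemma \ref{lem:Hyperspace}(i) the space $Y^H$ is contractible for $H\in\mathcal{P}$, while $Y^T$ is empty.

For a torus $A$, let $EA\to BA$ be the universal bundle given by the bar construction, which is functorial in $A$. The group $G$ acts on
\[\mathcal{E}=\hocolim_{H\in\mathcal{P}}E(T/H).\]
For $H\in\mathcal{P}$, the fixed set $\mathcal{E}^H$ is the homotopy colimit over the members of $\mathcal{P}$ containing $H$, and so it is contractible. Moreover, $\mathcal{E}^T$ is empty. By the equivariant Whitehead theorem, the two projections from $\mathcal{E}\times Y$ are $T$-homotopy equivalences. Since they are $G$-maps, $Y/T$ and $\mathcal{E}/T$ have isomorphic homology as $W$-modules.

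Identify $\mathcal{S}(V)$ with the poset of proper subtori of $T$, and consider the $W$-maps
\[\mathcal{E}/T=\hocolim_{H\in\mathcal{P}}B(T/H)\longleftarrow\hocolim_{H\in\mathcal{P}}B(T/H^\circ)\longrightarrow\hocolim_{S\in\mathcal{S}(V)}B(T/S).\]
The left-hand map is a rational homology equivalence, because each $T/H^\circ\to T/H$ is an isogeny. The right-hand map is a weak equivalence by cofinality of $H\mapsto H^\circ$. If $S$ corresponds to the subspace $U$, then $H_*(B(T/S);\Q)$ is naturally isomorphic to $\Sym(V/U)$, with $V/U$ in degree $2$.

Now consider the spectral sequence of the skeletal filtration of the last homotopy colimit. Its odd rows are zero. Row $0$ of the first page is the chain complex of the contractible poset $\mathcal{S}(V)$, and row $2k$, for $k\geq 1$, is the part of weight $k$ of $\Ch(V)$. By Proposition \ref{prop:Morse}, the second page is concentrated in column $r-1$, apart from a copy of $\Q$ at the origin. So the spectral sequence collapses. We obtain isomorphisms of $W$-modules
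\[\widetilde{H}_{r-1+2k}(Y/T;\Q)\cong H_{r-1}(\Ch(V))_{\text{weight }k}\neq 0\qquad(k\geq 1),\]
and the reduced homology vanishes in all other degrees. In view of \eqref{eq:Invariants} and Corollary \ref{cor:Invariants}, this proves the assertions about homology. In particular $Y/G$ is not contractible, and $2^M/G$ is not a Hilbert cube.

Finally, let $G=T$. Since $Y/T$ is a $Q$-manifold, the local homology of $2^M/T$ vanishes at every point of $Y/T$. As $2^M/T$ is contractible, its rational local homology in degree $i$ at the remaining point is $\widetilde{H}_{i-1}(Y/T;\Q)$. The least degree in which this is non-zero is $r+2$. Hence the homeomorphism type of $2^M/T$ determines $r$.
\end{proof}

\end{document}
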